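\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Von Neumann's inequality on non-Hilbertian spaces]
{Von Neumann's inequality with constant close to one on non-Hilbertian Banach spaces}
\author{Claude}
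\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex Banach space. Consider the estimate
$$
\norm{f(T)}\leq K\sup\{|f(z)|\,:\,|z|\leq1\},
$$
for all polynomials $f$ and all contractions $T\colon X\to X$. By a theorem of Foia\c s, it holds with $K=1$ only if $X$ is a Hilbert space. We prove that no larger constant forces $X$ to be even isomorphic to a Hilbert space: for every $\varepsilon>0$, the estimate holds with $K=1+\varepsilon$ on a separable uniformly convex space which contains $\ell^p$ and is $(1+\varepsilon)$-isomorphic to a subspace of $L^p$, for some $p>2$. The proof rests on a notion of rigid space, in which a contraction that almost fixes a three-dimensional subspace is close to the identity. We study the functional calculus of contractions on such spaces and we construct examples.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex Banach space and let $T\colon X\to X$ be a contraction. Write $\norm f_\infty$ for the supremum of a polynomial $f$ on the unit disc $\D$. We let $K(T)\in[1,\infty]$ be the least constant $K$ such that
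\begin{equation}\label{VN}
\norm{f(T)}\leq K\norm f_\infty\qquad\text{for every polynomial } f,
\end{equation}
and we let $K(X)$ be the supremum of $K(T)$ over all contractions on $X$. Von Neumann's inequality says that $K(X)=1$ if $X$ is a Hilbert space. The converse was obtained by Foia\c s \cite{Fo}.

\begin{theorem}\label{Foias}
If $K(X)=1$, then $X$ is isometric to a Hilbert space.
\end{theorem}

It follows from von Neumann's inequality that $K(X)$ is at most the Banach--Mazur distance from $X$ to a Hilbert space. On the other hand, the shift shows that $K(\ell^p)=\infty$ for every $p\neq2$, see e.g. \cite{BHS}. One is thus led to the isomorphic version of Theorem \ref{Foias}:
\begin{center}
\emph{If $K(X)<\infty$, is $X$ isomorphic to a Hilbert space?}
\end{center}
We refer to \cite[Chapter 1]{Pis} and \cite{Za} for this circle of questions. The paper \cite{Za} gives spectral conditions under which a given Banach space contraction satisfies (\ref{VN}), and \cite{BHS} studies the analogous estimate on the numerical range in Banach algebras. As far as we know, no answer to the above question has been published, even under the stronger assumption that $K(X)$ is close to $1$.

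Our main result is a negative answer, with the best possible constants. We show (see Theorem \ref{Main}) that for every $\varepsilon>0$ there is a separable uniformly convex space $X$, not isomorphic to a Hilbert space, such that
$$
K(X)\leq1+\varepsilon.
$$
Hence the infimum of $K(X)$ over non-Hilbertian spaces equals $1$. By Theorem \ref{Foias}, it is not attained.

The proof goes through a geometric result (see Theorem \ref{Rigid}). We construct almost isometric renormings of subspaces of $L^p$, with $p$ close to $2$, on which a contraction that almost fixes some three-dimensional subspace is close to the identity, with polynomial bounds. Qualitative rigidity of other kinds is known, notably the renormings with trivial isometries of \cite{Be,Ja} and the finite-dimensional spaces without small projections considered in \cite{Ko}. Here we need a uniform estimate, valid for all contractions.

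Section 2 introduces rigid spaces and establishes (\ref{VN}) on them. The examples are defined in Section 3. Their underlying space is a vector-valued variant of Szankowski's construction \cite{Sz}, and Lemma \ref{Trace} uses the trace method of Enflo \cite{En}. In Section 4 we prove that these examples are rigid and deduce the main result.

\section{Rigid spaces}
All spaces are complex. We let $B(X)$ be the algebra of bounded operators on $X$ and $\T$ the unit circle. Two norms are called $\eta$-close if their ratio lies in $[e^{-\eta},e^\eta]$.

\subsection{Definition and spectral consequences}

\begin{definition}\label{Def}
Let $A\geq1$ and $\delta\in(0,1)$. An infinite-dimensional Banach space $X$ is called $(A,\delta)$-rigid if the following two conditions hold.
\begin{itemize}
\item[(E)] Every subspace of dimension at most $e^{1/\delta}$ is $(1+\delta)$-isomorphic to a Hilbert space.
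\item[(R)] For every contraction $T\in B(X)$ and every three-dimensional subspace $F\subset X$,
$$
\norm{T-I}\leq\delta^{-A}\,\norm{(T-I)|_F}^{1/A}.
$$
\end{itemize}
\end{definition}

In this section $A$ is fixed and $\delta$ is small enough in terms of $A$. The letter $C$ stands for constants depending only on $A$. The symbol $o(1)$ stands for quantities bounded by a function of $(A,\delta)$ which tends to $0$ with $\delta$.

\begin{proposition}\label{Split}
Let $X$ be $(A,\delta)$-rigid and let $T\in B(X)$ be a contraction with $\dist(T,\T I)\geq\delta$. There exist an integer $1\leq m\leq\delta^{-C}$ and a projection $\Pi$ of rank at most $2$, commuting with $T$, such that:
\begin{itemize}
\item[(i)] the eigenvalues of $T^m$ on $\Ran\Pi$ have modulus at least $1-\delta$;
\item[(ii)] $\sum_{k\geq m}\norm{T^k(I-\Pi)}\leq\delta^2$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: localisation on the circle.}
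Set $c=\delta^{A(A+1)}/8$ and let $\zeta\in\T$. Applying (R) to $\overline\zeta T$, we get $\norm{(T-\zeta)|_F}\geq8c$ whenever $\dim F=3$.

It follows that $T-\zeta$ is bounded below by $c$ on a closed subspace of codimension at most $2$. Otherwise we could choose successively unit vectors $x_1,x_2,x_3$ and norming functionals $g_1,g_2,g_3$ such that $\norm{(T-\zeta)x_i}<c$ and $g_i(x_k)=0$ for $i<k$. The coefficients of a unit vector of their span are bounded by $1,2,4$, so $T-\zeta$ would have norm at most $7c$ there. Consequently $(T-\zeta)^2$ is bounded below by $c^2$ on a closed subspace $Y_\zeta$ of codimension at most $4$.

Let $n=\lceil2^{12}c^{-4}\rceil$ and put $D_\zeta(z)=\frac1n\sum_{k<n}(\overline\zeta z)^k$. Comparing coefficients, we have
$$
z^{n-1}=\sum_{\zeta^n=1}\zeta^{n-1}D_\zeta(z)^2.
$$
Moreover $\norm{(T-\zeta)D_\zeta(T)}\leq2/n$. Let $R=T^{n-1}$, and let $Y$ be the space of all $x$ such that $D_\zeta(T)^2x\in Y_\zeta$ whenever $\zeta^n=1$. Then $Y$ has codimension at most $4n$, and $\norm{R|_Y}\leq4/(nc^2)\leq1/4$.

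A closed subspace of codimension $d$ is the range of a projection of norm at most $2+\sqrt d$, see \cite[III.B]{Wo}. Composing $R$ with such a projection onto $Y$, we obtain an operator $E$ with
$$
\norm E\leq1/4\qquad\text{and}\qquad\operatorname{rank}(R-E)\leq4n.
$$
In particular, the spectral values of $R$ of modulus $>1/4$ are isolated eigenvalues of finite algebraic multiplicity.

\smallskip
\emph{Step 2: counting eigenvalues.}
Let $\eta$ be a small absolute multiple of $c$, let $Q=\lceil(3/\eta)^{18}\rceil$ and let $c_1=1/(10Q)$. We claim that $R$ has at most two eigenvalues of modulus $\geq1-c_1$, counted with algebraic multiplicity.

If not, there is a three-dimensional invariant subspace $F$ on which $|\det R^k|\geq1/2$ for all $k\leq Q$. Cramer's rule in an Auerbach basis bounds the inverses of these operators $R^k|_F$ by an absolute constant. Since $B(F)$ has real dimension $18$, two of the contractions $R^k|_F$, $0\leq k\leq Q$, are at distance at most $\eta$. Hence $\norm{(R^l-I)|_F}\leq8c$ for some $l\geq1$. By (R), $\norm{R^l-I}\leq\delta$. This contradicts $\norm{R^l|_Y}\leq1/4$.

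\smallskip
\emph{Step 3: a resolvent estimate.}
Let $Y_1=\Ran(R-E)$. For $|z|\leq2$ put
$$
W(z)=z(R-E)(I-zE)^{-1},\qquad q(z)=\det\bigl(I-W(z)|_{Y_1}\bigr).
$$
Then $\norm{W(z)}\leq8$, $q$ is holomorphic, $q(0)=1$, and
$$
(I-zR)^{-1}=(I-zE)^{-1}\bigl(I+(I-W(z)|_{Y_1})^{-1}W(z)\bigr)
$$
whenever $q(z)\neq0$. By Cramer's rule again, there is a number $P$, with $n\leq P\leq\delta^{-C}$, such that $|q(z)|$ and $\norm{q(z)(I-zR)^{-1}}$ are at most $e^P$.

Let $\beta_0=\min(c_1,\delta/P)$. By Step 2, we can choose $\beta\in\{\beta_0,\beta_0^5,\beta_0^{25}\}$ such that no eigenvalue $\lambda$ of $R$ satisfies $\beta^5<1-|\lambda|\leq\beta$. Let $\Pi$ be the Riesz projection of $R$ for the eigenvalues with $|\lambda|\geq1-\beta^5$. Let $\chi(z)=\prod(1-\lambda z)$, the product being over these eigenvalues, with multiplicity.

The function $G(z)=\chi(z)(I-zR)^{-1}$ is holomorphic near $\{|z|\leq1+\beta\}$. Since $q(0)=1$, the mean of $\log^+(1/|q|)$ on the circle $|z|=1+\beta$ is at most that of $\log^+|q|$, hence at most $P$. The mean of $\log^+\norm G$ on this circle is therefore at most $CP$. By subharmonicity, $\log\norm{G(z)}\leq CP/\beta$ for $|z|=1+\beta/2$. On this smaller circle $|\chi|\geq(\beta/4)^2$, so the Riesz formula yields
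$$
\norm{R^k(I-\Pi)}\leq\exp(CP/\beta-k\beta/3),\qquad k\geq0.
$$
Take $k_0=\lceil\beta^{-3}\rceil$ and $m=(n-1)k_0$. Then (i) holds, because $(1-\beta^5)^{k_0}\geq1-2\beta^2$. As $n\leq P\leq\delta/\beta$, the sum in (ii) is at most $C\beta^{-2}\exp\bigl((C\delta-\frac13)\beta^{-2}\bigr)\leq\delta^2$.
\end{proof}

\subsection{Two lemmas on Hilbert space}
In this subsection $\eta>0$ is smaller than an absolute constant.

\begin{lemma}\label{Two}
Let $S$ act on a Hilbert space of dimension at most $2$. Assume that its spectral radius is $<1$ and that $\norm{S^k}\leq1+\eta$ for all $k$. Then $S$ is a contraction for a Hilbert norm which is $C\eta^{1/3}$-close to the given one.
\end{lemma}

\begin{proof}
We may assume that $S=\bigl(\begin{smallmatrix}\lambda_1&b\\0&\lambda_2\end{smallmatrix}\bigr)$ in an orthonormal basis. For $t\geq1$, such a matrix has norm at most $t$ if and only if $t^2|b|^2\leq(t^2-|\lambda_1|^2)(t^2-|\lambda_2|^2)$. Put
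$$
\alpha_i=1-|\lambda_i|^2,\quad\Delta=|\lambda_1-\lambda_2|,\quad\mu=\max(\alpha_1,\alpha_2,\Delta),\quad\sigma=\eta^{1/3},
$$
and $k=\max(1,\lfloor\sigma/\mu\rfloor)$. The off-diagonal entry of $S^k$ is $b_k=b\sum_{j<k}\lambda_1^j\lambda_2^{k-1-j}$. Either $k=1$ or $k\mu\leq\sigma$, so $|b_k|\geq(1-C\sigma)k|b|$.

On the other hand $|b_k|^2\leq(3\eta+k\alpha_1)(3\eta+k\alpha_2)$ and $\eta/k\leq2\sigma^2\mu$. Since $\mu\leq\sqrt{\alpha_1\alpha_2}+2\Delta$, we deduce that
$$
|b|\leq(1+C\sigma)\sqrt{\alpha_1\alpha_2}+C\sigma\Delta.
$$
Conjugation by $\bigl(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\bigr)$ adds $\tau(\lambda_2-\lambda_1)$ to $b$, so a choice of $|\tau|\leq C\sigma$ removes the last term. A diagonal conjugation then removes the factor $1+C\sigma$.
\end{proof}

An operator is similar to a contraction as soon as one of its powers is, see \cite{Ha}, and \cite{Ba} for far-reaching extensions. The usual averaging argument does not keep the similarity constant close to $1$. The next lemma does.

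\begin{lemma}\label{Root}
Let $S$ act on a finite-dimensional Hilbert space $(H,|\cdot|)$, let $\ell\geq1$ be an integer and assume that $\norm S\leq1+\eta/\ell$. If $S^\ell$ is a contraction for a Hilbert norm $|\cdot|_*$ which is $\eta$-close to $|\cdot|$, then $S$ is a contraction for a Hilbert norm which is $C\sqrt\eta$-close to $|\cdot|$.
\end{lemma}

\begin{proof}
Let $\tau=1+\eta/\ell$. A unitary dilation of $S/\tau$ provides a Hilbert space $\cK$ and isometries $V_0,\ldots,V_\ell\colon H\to\cK$ with $V_j^*V_i=(S/\tau)^{j-i}$ for $i\leq j$. Set $A_i=\tau^{-i}V_i$ and $B_j=\tau^jV_j^*$, so that
\begin{equation}\label{BA}
B_jA_i=S^{j-i},\qquad0\leq i\leq j\leq\ell.
\end{equation}

We first renorm $\cK$. Taking adjoints with respect to $|\cdot|_*$, let
$$
D_0=(e^{4\eta}-B_\ell^*B_\ell)^{1/2},\qquad D=\bigl(I-(S^\ell)^*S^\ell\bigr)^{1/2}.
$$
Then $\norm{D_0A_0x}^2\leq|Dx|_*^2+7\eta|x|_*^2$. Hence $(Dx,\sqrt{7\eta}\,x)\mapsto D_0A_0x$ extends to a contraction. This means that $D_0A_0=W_1D+\sqrt{7\eta}\,W_2$ for some contractions $W_1,W_2\colon(H,|\cdot|_*)\to\cK$. Let $D_1=D_0-\sqrt{7\eta}\,W_2B_0$, so that $D_1A_0=W_1D$, and define
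$$
\norm k_*^2=|B_\ell k|_*^2+\norm{D_1k}^2,\qquad k\in\cK.
$$
This Hilbert norm is $C\sqrt\eta$-close to that of $\cK$. Both $A_0$ and $B_\ell$ are contractions between $|\cdot|_*$ and $\norm\cdot_*$.

Now let $q_0=q_\ell=|\cdot|_*$ and, for $0<j<\ell$,
$$
q_j(x)=\inf\bigl\{\norm k_*\,:\,k\in A_0H+\cdots+A_jH,\ B_jk=x\bigr\}.
$$
These are Hilbert norms. They are $C\sqrt\eta$-close to $|\cdot|$, since $B_jA_j=I$ and $\norm{A_j},\norm{B_j}\leq e^\eta$. By (\ref{BA}), $B_{j+1}=SB_j$ on $A_0H+\cdots+A_jH$. Together with the contractivity of $A_0$ and $B_\ell$, this gives $q_{j+1}(Sx)\leq q_j(x)$ for $0\leq j<\ell$. Thus $S$ is a contraction for $\bigl(\frac1\ell\sum_{j<\ell}q_j^2\bigr)^{1/2}$.
\end{proof}

\subsection{Von Neumann's inequality on rigid spaces}

\begin{theorem}\label{Criterion}
For all $A\geq1$ and $\varepsilon>0$, there exists $\delta_0>0$ such that every $(A,\delta)$-rigid space $X$ with $\delta<\delta_0$ satisfies $K(X)\leq1+\varepsilon$.
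\end{theorem}

\begin{proof}
It suffices to show that $K(T)\leq1+o(1)$ when $\norm T<1$. Let $f=\sum_kf_kz^k$ be a polynomial with $\norm f_\infty\leq1$, and put $f_k=0$ for $k<0$.

\smallskip
\emph{Step 1: reduction to the case $\dist(T,\T I)\geq\delta$.}
Assume that $\dist(T,\T I)<\delta$. Multiplying $T$ by a unimodular scalar, we may write $T=e^B$ with $\norm B=\dist(B,i\mathbb RI)\leq2\delta$. Here $B\neq0$, as $\norm T<1$. Choose $n\geq1$ such that $4\delta\leq n\norm B\leq6\delta$, and let $S=T^n=I+nB+O(\delta^2)$.

If $\norm{S-\zeta}<\delta$ for some $\zeta\in\T$, then $\zeta=1+i\tau+O(\delta^2)$ with $\tau$ real, and $\norm{nB-i\tau}<4\delta$. This is impossible, so $\dist(S,\T I)\geq\delta$.

For $0\leq i,j<n$, let $P_{ji}(w)=\sum_{k\geq0}f_{kn+i-j}w^k$. Then
$$
\sum_iP_{ji}(z^n)z^i=z^jf(z).
$$
For $w\in\T$, the $n$ vectors $(z^i)_i$ with $z^n=w$ thus form an orthogonal basis of eigenvectors of the matrix $(P_{ji}(w))$. This matrix is therefore a contraction. The same identity gives $T^nf(T)=\frac1n\sum_{i,j}T^{n-j}P_{ji}(S)T^i$. Expanding the exponentials, we obtain
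$$
T^nf(T)=\sum_{l,l'\geq0}\frac{(nB)^{l+l'}}{l!\,l'!}\,q_{ll'}(S),
\qquad q_{ll'}=\frac1n\sum_{i,j}\Bigl(1-\frac jn\Bigr)^{l'}P_{ji}\,\Bigl(\frac in\Bigr)^l.
$$
Since $\norm{q_{ll'}}_\infty\leq1$ and $\norm{T^{-n}}\leq e^{6\delta}$, it follows that $K(T)\leq e^{18\delta}K(S)$. We may therefore assume that $\dist(T,\T I)\geq\delta$.

\smallskip
\emph{Step 2: a finite-dimensional model.}
Take $m$ and $\Pi$ from Proposition \ref{Split}. Fix a unit vector $x$ and let $x'=x-\Pi x$. On $H=\Ran\Pi\oplus\C^m$, let $\widetilde T$ be the direct sum of $T|_{\Ran\Pi}$ and of the nilpotent forward shift. Define
$$
J(y,\alpha)=y+\sum_{l=0}^{m-1}\alpha_lT^lx',\qquad\tn{(y,\alpha)}^2=\norm{J(y,\alpha)}^2+\delta^2\norm\alpha_2^2.
$$
By Proposition \ref{Split}(ii), $\norm{(J\widetilde T^k-T^kJ)(y,\alpha)}\leq\delta^2\norm\alpha_2$. Hence $\tn{\widetilde T^k}\leq1+\delta$ for all $k$. For $h=(\Pi x,(1,0,\ldots,0))$ we have $\tn h\leq1+\delta$ and $\norm{Jf(\widetilde T)h-f(T)x}\leq\delta^2$, whence
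\begin{equation}\label{Model}
\norm{f(T)x}\leq(1+\delta)\tn{f(\widetilde T)}+\delta^2.
\end{equation}
As $m+2\leq e^{1/\delta}$, condition (E) applies to $\Ran J$. Thus $\tn\cdot$ is $\delta$-close to a Hilbert norm $|\cdot|$ on $H$, for which $\norm{\widetilde T^k}\leq1+C\delta$.

\smallskip
\emph{Step 3: renorming the model.}
Let $\ell=\lceil\delta^{-1/2}\rceil$ and let $r\geq0$ be the least integer with $\ell^r\geq m$. Note that $r\leq C$. We have $\widetilde T^{\ell^r}=S_1\oplus0$, where the eigenvalues of $S_1$ have modulus in $[1-2\sqrt\delta,1)$. Since $S_1$ acts in dimension at most $2$ and $\norm{S_1}\leq1+C\delta$, we get $\norm{S_1^{-1}}\leq1+o(1)$.

The projection $S_1^{-1}\widetilde T^{\ell^r}$ onto $\Ran\Pi$ therefore has norm at most $1+o(1)$, so the two summands of $H$ are orthogonal up to $o(1)$. By Lemma \ref{Two}, $\widetilde T^{\ell^r}$ is a contraction for a Hilbert norm which is $o(1)$-close to $|\cdot|$.

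Now apply Lemma \ref{Root} successively to $\widetilde T^{\ell^{r-1}},\ldots,\widetilde T^\ell,\widetilde T$, always with $|\cdot|$ as the reference norm. This is possible because $\ell\delta=o(1)$. As $r\leq C$, we find that $\widetilde T$ is a contraction for a Hilbert norm which is $o(1)$-close to $|\cdot|$. Von Neumann's inequality and (\ref{Model}) complete the proof.
\end{proof}

\section{Construction of the spaces}
From now on $L$ is a sufficiently large perfect square. The constants $c,C>0$ and those implied by $O(\cdot)$ are absolute. The symbol $o(1)$ denotes a quantity bounded by a function of $L$ alone which tends to $0$. We put
$$
L_j=L^{100^j}\quad(0\leq j\leq9),\qquad\theta=\frac1{L_9},\qquad\frac1p=\frac12-\theta,
$$
$$
\kappa=L^{-10},\qquad\omega_0=L^{-11},\qquad\rho=L^{-12},\qquad\omega_j=L_j^{-3}\quad(1\leq j\leq8).
$$

\subsection{A subspace of $L^p$}
Consider a Hilbertian direct sum of ten copies of $\ell^2$,
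$$
H=H_0\oplus H'\oplus H_1\oplus\cdots\oplus H_8,
$$
and let $H_+=H_1\oplus\cdots\oplus H_8$. Fix a countable dense set of rank one orthogonal projections on $H_0$. List it as a sequence $(P_n)_{n\geq1}$ in which each member occurs infinitely often. Write $P_n^0=P_n$ and $P_n^1=I-P_n$.

Below, $w$ is a finite word in the letters $0,1$, of length $|w|$, and $d,t\in\{0,1\}$, $s\in\{-1,1\}$. Number the quadruples $(n\bmod3,d,s,t)$ from $0$ to $23$. The number $\chi$ attached to $(n,d,s,t)$ is called its \emph{colour}. A \emph{block} of type $(n,d,s,t)$ is a maximal set of words of length $n$ which coincide outside the positions $\{i<n:i\equiv\chi\bmod24\}$. It has at least $2^{n/24-1}$ elements.

Let $x=(h,(c_w)_{|w|\geq1})$, where $h\in H$ and $(c_w)$ is a finitely supported family in $H_0$. Set
$$
\norm x^p=\norm h^p+\sum_{n\geq1}\sum_{d,s,t}\sum_B\Bigl(\sum_{w\in B}\norm{P_n^t(c_w+sc_{wd})}^2\Bigr)^{p/2},
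$$
where $B$ runs over the blocks of type $(n,d,s,t)$. Let $Z$ be the completion for this norm. The vectors $P_n^t(c_w+sc_{wd})$ will be called the coordinates of $x$.

By definition, $Z$ is a subspace of an $\ell^p$-sum $\cL=(\bigoplus_i\cK_i)_p$ of Hilbert spaces, one of which is $H$. We let $\cH=(\bigoplus_i\cK_i)_2$, and we regard $H$ as a subspace of both $Z$ and $\cH$. Using Gaussian variables, $\cL$ embeds isometrically into $L^p$. We will use two facts about $L^p$. By Lewis's theorem \cite{Le}, a $k$-dimensional subspace is $k^\theta$-isomorphic to a Hilbert space. Also, see \cite{BCL},
\begin{equation}\label{Smooth}
\norm{x+y}^2+\norm{x-y}^2\leq2\norm x^2+2(p-1)\norm y^2.
\end{equation}

Let $c_\emptyset$ be the $H_0$-component of $h$. For every word $w$, let $b_w\colon Z\to H_0$ be the map $x\mapsto c_w$, and let $a_w\colon H_0\to Z$ be the inclusion at position $w$. Then $\norm{b_w}\leq2$ and $\norm{a_w}\leq12$.

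Number the triples $(\epsilon,d,s)$, where $\epsilon\in\{0,1\}$, by $j=1,\ldots,8$. Define
$$
G_j=\overline{\operatorname{span}}\Bigl(H'\cup H_j\cup\bigl\{(a_w+sa_{wd})u\,:\,u\in H_0,\ |w|\equiv\epsilon\bmod2\bigr\}\Bigr)
$$
and $d_j(x)=\dist(x,G_j)$. If $|w|\equiv\epsilon\bmod2$, then $b_w-sb_{wd}$ vanishes on $G_j$. If $\epsilon=1$, then $b_\emptyset$ vanishes on $G_j$. Using these maps and the projections onto the $H_i$, we see that
\begin{equation}\label{Far}
d_j(u)\geq\norm u/3\quad(u\in H_0),\qquad d_j(u)=\norm u\quad(u\in H_i,\ 1\leq i\neq j).
\end{equation}
For $T\in B(Z)$, let
$$
\gamma(T)=\max_j\,\sup\{d_j(Tz)\,:\,z\in G_j,\ \norm z\leq1\}.
$$

\begin{lemma}\label{Trace}
For every $T\in B(Z)$, there exists $\lambda\in\C$ such that
$$
\norm{b_\emptyset Ta_\emptyset-\lambda I}\leq C\theta^{-2}\gamma(T)+C\theta\norm T.
$$
\end{lemma}

\begin{proof}
Let $D_n=2^{-n}\sum_{|w|=n}b_wTa_w\in B(H_0)$. We have the identities
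\begin{align}
b_wTa_w-b_{wd}Ta_{wd}&=\frac12\sum_s(b_w+sb_{wd})T(a_w-sa_{wd}),\label{Id1}\\
b_wTa_w&=\frac14\sum_{s,s'}(b_w+sb_{wd})T(a_w+s'a_{wd}).\label{Id2}
\end{align}
The first one shows that $\norm{D_n-D_{n+1}}\leq C\gamma(T)$ for all $n\geq0$.

We claim that if $n\geq2$, and if $s'\neq s$ or $t'\neq t$, then
\begin{equation}\label{Gain}
\Bigl\Vert2^{-n}\sum_{|w|=n}P_n^t(b_w+sb_{wd})T(a_w+s'a_{wd})P_n^{t'}\Bigr\Vert\leq C2^{-\theta n/24}\norm T.
\end{equation}
Let $B$ be a block of type $(n,d,s,t)$, with colour $\chi$, and let $u\in H_0$ be a unit vector. The sum over $w\in B$, applied to $u$, is the average of $\Lambda Ty$ over all signs $(\epsilon_w)$, where
$$
\Lambda=\sum_{w\in B}\epsilon_wP_n^t(b_w+sb_{wd}),\qquad y=\sum_{w\in B}\epsilon_w(a_w+s'a_{wd})P_n^{t'}u.
$$
Clearly $\norm\Lambda\leq|B|^{1/2}$. The vector $y$ has at most $20|B|$ nonzero coordinates, each of norm at most $2$. They are indexed by the words $w\in B$, by their parents, and by the words $wd$.

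None of these coordinates has colour $\chi$. Indeed the lengths $n\pm1$ carry other colours, and $(1+ss')P_n^tP_n^{t'}=0$. Two distinct words of $B$ differ at a position $i<n$ with $i\equiv\chi\bmod24$. Hence a block of any other colour carries at most one nonzero coordinate of $y$. Thus $\norm y\leq C|B|^{1/p}$ and $\norm{\Lambda Ty}\leq C|B|^{1-\theta}\norm T$. Summing over $B$ gives (\ref{Gain}).

By (\ref{Id1}), (\ref{Id2}) and (\ref{Gain}), the operators $D_n-D_{n+1}$ and $P_n^tD_nP_n^{1-t}$ have norm at most $C2^{-\theta n/24}\norm T$. So $(D_n)$ converges in norm, and its limit commutes with a dense set of rank one orthogonal projections. The limit is therefore a scalar $\lambda$, and
$$
\norm{D_0-\lambda I}\leq Cn\gamma(T)+C\theta^{-1}2^{-\theta n/24}\norm T,\qquad n\geq2.
$$
It remains to take $n=\theta^{-2}$.
\end{proof}

We will compare $Z$ with $\cH$ through the homogeneous Mazur map
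$$
M\colon\cL\to\cH,\qquad(Mx)_i=\bigl(\norm{x_i}/\norm x\bigr)^{p/2-1}x_i.
$$
It preserves the norm, commutes with scalars, and is the identity on $H$. For $v\in\cH$, define a functional $v^\sharp$ on $\cL$, of norm $\norm v$, by
$$
v^\sharp(x)=\sum_i\bigl(\norm{v_i}/\norm v\bigr)^{2\theta}\ip{x_i}{v_i}.
$$
The following estimates are of the type introduced by Kalton and Peck \cite{KP}.

\begin{lemma}\label{Mazur}
We have $|v^\sharp(x)-\ip{Mx}v|\leq C\theta\norm x\norm v$ and
$$
\Bigl\Vert M\Bigl(\sum_kx_k\Bigr)-\sum_kMx_k\Bigr\Vert\leq C\theta\sum_k\norm{x_k}.
$$
\end{lemma}

\begin{proof}
Let $x,v$ be unit vectors, $\alpha_i=\norm{(Mx)_i}$ and $\beta_i=\norm{v_i}$. Then $x_i=\alpha_i^{-2\theta}(Mx)_i$. The first estimate follows from the elementary inequality $\alpha\beta|(\beta/\alpha)^{2\theta}-1|\leq C\theta(\alpha^2+\beta^2)$. The second follows from the first and the linearity of $v^\sharp$.
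\end{proof}

\subsection{A perturbation of the Hilbert norm}
For $0\leq j\leq8$, choose a linear isometry
$$
U_j\colon\cH\otimes(\cH\otimes\overline\cH)^{\otimes L_j}\longrightarrow\cH,
$$
where the tensor products are Hilbertian. For $j\geq1$ we require that its range lies in $H_j$. We require that $U_0$ maps the tensors with first factor in $H_+$ into $H'$, and those with first factor in $H_+^\perp$ into $H_0$. We also fix a unit vector $e_0\in H_0$ and a linear isometry $U\colon\cH\to H_0\ominus\C e_0$.

For a unit vector $u\in\cH$, set
$$
\Phi_j(u)=U_j\bigl(u\otimes(u\otimes\overline u)^{\otimes L_j}\bigr),\qquad h_j(u)=\re\ip{\Phi_j(u)}u,
$$
$$
\psi(u)=|\ip u{e_0}|^2\re\ip{Uu}u.
$$
Extend $h_j$ and $\psi$ to positively $1$-homogeneous functions, and define
$$
\nu(u)=\norm u+\kappa\psi(u)+\sum_{j=0}^8\omega_jh_j(u).
$$
Gradients are taken with respect to $\re\ip\cdot\cdot$. On the unit sphere, $\nabla\psi$ and $\nabla h_j$ are real polynomial maps of degree at most $5$ and $2L_j+3$. The Hessians of $\psi$ and $h_j$ are bounded there by $C$ and $CL_j^2$, so that of $\nu-\norm\cdot$ is $O(L^{-9})$. These Hessians vanish in the radial direction, whereas that of $\norm\cdot$ is the identity in the tangential directions. Hence $\nu$ is convex. It is invariant under unimodular scalars, so it is a norm. This norm is $C\kappa$-close to $\norm\cdot$.

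Direct differentiation shows that, for unit vectors $u$,
\begin{equation}\label{Psi}
\nabla\psi(u)=0\ \text{ if }u\perp e_0,\qquad\nabla\psi(u)\in|\ip u{e_0}|^2U^*u+H_0\ \text{ if }u\in H_0.
\end{equation}

\begin{lemma}\label{Grad}
On the unit sphere of $\cH$, write $\nabla h_j=\Phi_j+r_j$.
\begin{itemize}
\item[(i)] We have $\norm{r_j(u)}\leq CL_j^{1/2}\norm{U_j^*u}$.
\item[(ii)] The mean of $\norm{r_j}^2$ over the unit sphere of any three-dimensional subspace $F\subset\cH$ is at most $C/L_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $l=L_j$ and $\varphi(u)=u\otimes(u\otimes\overline u)^{\otimes l}$. Single out the $l$ factors $\cH$ of $(\cH\otimes\overline\cH)^{\otimes l}$. Let $Q_u$ be the orthogonal projection onto the closed span of the elementary tensors in which all but at most one of these $l$ factors are equal to $u$.

If $v\perp u$, then $\re\ip{r_j(u)}v=\re\ip{D\varphi(u)v}{U_j^*u}$. Here $D\varphi(u)v$ is a sum of $2l+1$ pairwise orthogonal tensors of norm $\norm v$, all in $\Ran Q_u$. By homogeneity, the component of $r_j(u)$ along $\C u$ has norm at most $2|\ip{\varphi(u)}{U_j^*u}|$, and $\varphi(u)\in\Ran Q_u$. Therefore
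$$
\norm{r_j(u)}\leq C\sqrt l\,\norm{Q_uU_j^*u},
$$
which gives (i).

Let $\pi_u$ be the orthogonal projection onto $\C u$. On the $l$ chosen factors we have $Q_u\leq2\bigl(\frac12(I+\pi_u)\bigr)^{\otimes l}$. By Schur's lemma, the mean of $\pi_u^{\otimes k}$ over the unit sphere of $F$ is $\binom{k+2}2^{-1}$ times the projection onto the $k$-th symmetric power of $F$. So the mean of $Q_u$ has norm at most
$$
2^{1-l}\sum_{k=0}^l\binom lk\binom{k+2}2^{-1}\leq\frac{16}{l^2}.
$$
If $(f_i)$ is an orthonormal basis of $F$ and $u\in F$ is a unit vector, then $\norm{Q_uU_j^*u}^2\leq\sum_{i=1}^3\norm{Q_uU_j^*f_i}^2$. Taking the mean, we obtain (ii).
\end{proof}

\subsection{The space $X$}
For $x\in Z$, let
\begin{align*}
N_1(x)&=\sup\bigl\{|v^\sharp(x)|\,:\,v\in\cH,\ |\ip uv|\leq\nu(u)\text{ for all }u\in\cH\bigr\},\\
N_0(x)&=\theta\norm x+\inf_{z\in Z}\bigl(N_1(x-z)^2+\theta^{-1}\norm z^2\bigr)^{1/2},\\
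N(x)&=N_0(x)+\rho\sum_{j=1}^8d_j(x).
\end{align*}
We define $X=(Z,N)$, and we let $N^*$ be the dual norm. The notation $\norm x$ continues to refer to the original norm of $Z$.

\begin{lemma}\label{Basic}
\begin{itemize}
\item[(i)] We have $|N_0(x)-\nu(Mx)|\leq C\theta\norm x$. The norm $N$ is uniformly convex and $C\kappa$-close to $\norm\cdot$, and $X$ satisfies {\rm(E)} with $\delta=1/L$.
\item[(ii)] If $q$ is $N_0$ or one of the $d_j$, and if $q(x)\geq1/2$, then
$$
q(x+y)+q(x-y)\leq2q(x)+C\theta^{-1}\norm y^2.
$$
\item[(iii)] On any subspace $E\subset Z$ of dimension at most $4$, there is a Hilbertian seminorm $q_j$ with $|q_j-d_j|\leq\theta^{3/4}\norm\cdot$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{Mazur}, $|N_1(x)-\nu(Mx)|\leq C\theta\norm x$. Since $N_1\leq2\norm\cdot$, the infimum in the definition of $N_0$ lies between $(1+4\theta)^{-1/2}N_1(x)$ and $N_1(x)$. This gives the two comparisons. The norm $N$ is the sum of a uniformly convex norm and a bounded seminorm, hence is uniformly convex. Condition (E) follows from Lewis's theorem, because $e^{L\theta+C\kappa}\leq1+1/L$.

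(ii) Inequality (\ref{Smooth}) holds with $d_j(x\pm y)$ and $d_j(x)$ in place of $\norm{x\pm y}$ and $\norm x$. It also holds for the infimum defining $N_0$, with constant $2(p-1)\theta^{-1}$, as one sees by replacing $z$ with $z\pm y$. The assertion follows by concavity of the square root.

(iii) Take a $\theta$-net of the unit sphere of $E$ with at most $(3/\theta)^8$ points. Let $G\subset G_j$ be spanned by their nearest points in $G_j$. Then $0\leq\dist(\cdot,G)-d_j\leq2\theta\norm\cdot$ on $E$. By Lewis's theorem, $E+G$ carries a Hilbert norm which is $C\theta\log(1/\theta)$-close to $\norm\cdot$. Let $q_j$ be the distance to $G$ for this norm.
\end{proof}

Lemmas \ref{Mazur} and \ref{Basic}(i), together with Taylor's formula for $\nu$, give
\begin{equation}\label{Taylor}
N_0(x+\sqrt\theta\,y)-N_0(x)=\sqrt\theta\,\re\ip{My}{\nabla\nu(Mx)}+O(\theta)
\end{equation}
whenever $1/2\leq\norm x\leq2$ and $\norm y\leq1$.

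\section{Rigidity of $X$ and the main result}
This section is mostly devoted to the following statement.

\begin{theorem}\label{Rigid}
There is an absolute constant $A$ such that $X$ is $(A,1/L)$-rigid for every sufficiently large perfect square $L$.
\end{theorem}

The proof has three stages. Starting from an almost fixed subspace, the terms $h_j$ of the norm produce almost fixed vectors near each $H_j$. The terms $d_j$ then force each $G_j$ to be almost invariant, so that Lemma \ref{Trace} applies. Finally the term $\psi$ carries the information from $H_0$ to the whole space.

\subsection{Almost fixed vectors}
Fix a contraction $T$ on $X$, a three-dimensional subspace $F_0$ and a number $\tau\in(0,1]$ such that $N(Tx-x)\leq\tau N(x)$ on $F_0$. We call a quantity \emph{negligible} if it is at most $L^C\tau^{1/C}$ for an absolute constant $C$. This property is preserved by square roots and by multiplication by fixed powers of $L$.

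To prove (R), it suffices to show that $\norm{T-I}$ is negligible. Only finitely many negligible bounds will occur, and we may assume that each of them is at most $\theta^3$. Indeed, otherwise $\tau\geq L^{-C}$ and the conclusion is trivial.

A vector $x\in X$ is \emph{almost fixed} if $N(Tx-x)$ is negligible. We use the same word for functionals, with respect to $T^*$, and for subspaces whose unit vectors are almost fixed. We say that $v\in\cH$ is \emph{represented with error $\eta$} if there is an almost fixed $g\in X^*$ such that
$$
|g(y)-\ip{My}v|\leq\eta\norm y,\qquad y\in X.
$$
If $g_k$ represents $v_k$ with error $\eta_k$, and if $\sum|\alpha_k|\leq L^C$, then $\sum\overline{\alpha_k}g_k$ represents $\sum\alpha_kv_k$ with error $\sum|\alpha_k|\eta_k$.

\begin{lemma}\label{Dual}
\begin{itemize}
\item[(i)] If $x$ is almost fixed and $\norm x\leq2$, there is an almost fixed $g$ with $N^*(g)\leq1$ and $\re g(x)\geq N(x)-\theta/2$.
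\item[(ii)] Let $1/2\leq\norm x\leq2$, $N^*(g)\leq1$ and $\re g(x)\geq N(x)-\theta$. Then for $\norm y\leq1$,
\begin{equation}\label{Sub}
\re g(y)\leq\re\ip{My}{\nabla\nu(Mx)}+\rho\sum_j\frac{d_j(x+\sqrt\theta\,y)-d_j(x)}{\sqrt\theta}+C\sqrt\theta.
\end{equation}
In particular, if $g$ is almost fixed, it represents $\nabla\nu(Mx)$ with error $C\rho$.
\item[(iii)] Let $g$ represent a unit vector $\xi\in H$ with error $\eta\leq1/10$. There is an almost fixed $x$ such that $N(x)\leq1$, $N^*(g)-\re g(x)$ is negligible, and $\norm{x-\xi}\leq C\sqrt{\eta+\kappa}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g_0$ be a norming functional for $x$ and let $g=\frac1m\sum_{k<m}T^{*k}g_0$. Then $N^*(T^*g-g)\leq2/m$ and $\re g(x)\geq N(x)-mN(Tx-x)$. Take $m=\lceil\sigma^{-1/2}\rceil$, where $\sigma>0$ is a negligible bound for $N(Tx-x)$.

(ii) We have $\sqrt\theta\,\re g(y)\leq N(x+\sqrt\theta\,y)-N(x)+\theta$, so (\ref{Sub}) follows from (\ref{Taylor}). For the last assertion, apply (\ref{Sub}) to the unimodular multiples of $y$.

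(iii) Average the orbit of a vector norming $g$, as in (i). This gives all the properties except the last one. Now $N^*(g)\geq|g(\xi)|/N(\xi)\geq1-C(\eta+\kappa)$. Hence $\re\ip{Mx}\xi\geq1-C(\eta+\kappa)$, while $\norm{Mx}\leq1+C\kappa$. Thus $\norm{Mx-\xi}\leq C\sqrt{\eta+\kappa}$, and we conclude by Lemma \ref{Mazur}.
\end{proof}

\begin{proposition}\label{Reach}
There is an almost fixed three-dimensional subspace whose unit vectors are at distance $o(1)$ from $H_0$. Moreover, for each $j=1,\ldots,8$, some unit vector $\xi_j\in H_j$ is represented with error $CL^{-25}$.
\end{proposition}

\begin{proof}
Let $F$ be any almost fixed three-dimensional subspace and let $0\leq j\leq8$. Let $\widetilde F\subset\cH$ be spanned by the images under $M$ of an Auerbach basis of $F$. By Lemma \ref{Mazur}, there is a linear bijection $\iota\colon\widetilde F\to F$ with $\norm{M\iota u-u}\leq C\theta\norm u$.

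Average over the orthonormal pairs of $\widetilde F$ and use Lemma \ref{Grad}(ii). We find such a pair $f_1,f_2$ for which the circle $u_t=(e^{it}f_1+f_2)/\sqrt2$ satisfies
$$
\frac1{2\pi}\int_0^{2\pi}\norm{r_j(u_t)}^2\,dt\leq\frac C{L_j}.
$$
Let $v_m$ be the $m$-th Fourier coefficient of $t\mapsto\Phi_j(u_t)$. Since
$$
\ip{\Phi_j(u_t)}{\Phi_j(u_{t'})}=2^{-2L_j-1}e^{-iL_j(t-t')}\bigl(1+e^{i(t-t')}\bigr)^{2L_j+1},
$$
the $v_m$ are pairwise orthogonal and $\norm{v_m}^2=2^{-2L_j-1}\binom{2L_j+1}{L_j+m}$. We only consider the three integers $m$ with $\sqrt{L_j}\leq m\leq\sqrt{L_j}+2$. For these, $\norm{v_m}\geq cL_j^{-1/4}$.

The functions $u_t$, $\nabla\psi(u_t)$ and $\nabla h_i(u_t)$, $i<j$, are trigonometric polynomials of degree less than $m$. For $i>j$ we have $\norm{\omega_i\nabla h_i}\leq L_j^{-200}$, by Lemma \ref{Grad}(i). Hence the $m$-th Fourier coefficient of $\nabla\nu(u_t)$ is
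\begin{equation}\label{Coef}
\omega_j\bigl(v_m+O(L_j^{-1/2})\bigr).
\end{equation}

Let $x_t=\iota u_t$. By Lemma \ref{Dual}(i) and the continuity of $t\mapsto x_t$, there is a step function $t\mapsto g_t$ of almost fixed functionals with $N^*(g_t)\leq1$ and $\re g_t(x_t)\geq N(x_t)-\theta$. Put
$$
g^{(m)}=\frac1{2\pi}\int_0^{2\pi}e^{imt}g_t\,dt.
$$
This functional is almost fixed. By Lemma \ref{Dual}(ii), it represents (\ref{Coef}) with error $C\rho$.

\smallskip
\emph{The case $j=0$.}
Here $\rho\leq\omega_0L^{-1/2}$. So the three orthonormal vectors $v_m/\norm{v_m}$ of $H'\oplus H_0$ are represented with error $CL^{-1/4}$. By Lemma \ref{Dual}(iii), there are almost fixed vectors at distance $o(1)$ from them. These span an almost fixed three-dimensional subspace $F'$, whose unit vectors are at distance $o(1)$ from $H'\oplus H_0$.

We apply this first to $F_0$, and then to the resulting subspace $F'$. At the second application, the projection $P_+$ onto $H_+$ satisfies $\norm{P_+f_1}+\norm{P_+f_2}=o(1)$. The $H'$-component of $\Phi_0(u_t)$ is
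$$
U_0\bigl(P_+u_t\otimes(u_t\otimes\overline{u_t})^{\otimes L}\bigr).
$$
The Fourier coefficients of $(u_t\otimes\overline{u_t})^{\otimes L}$ have squared norms $2^{-2L}\binom{2L}{L+k}\leq CL^{-1/2}$. So the $H'$-component of $v_m$ is $o(1)\norm{v_m}$. This proves the first assertion.

\smallskip
\emph{The case $j\geq1$.}
Take for $F$ the subspace just obtained. By (\ref{Far}), $d_i(x_t)\geq1/4$ for all $i$ and $t$. This allows us to improve the error $C\rho$.

Fix a unit vector $y\in X$. Let $q_i$ be the seminorms given by Lemma \ref{Basic}(iii) on $F+\C y$, and let $(\cdot,\cdot)_i$ be the associated Hermitian forms. Applying (\ref{Sub}) to all unimodular multiples of $y$, we get
$$
g_t(y)=\ip{My}{\nabla\nu(u_t)}+\rho\sum_{i=1}^8\frac{(y,x_t)_i}{q_i(x_t)}+O(\theta^{1/4}).
$$
As $q_i(x_t)\geq1/5$, the tenth derivative in $t$ of the above sum is bounded by an absolute constant. Its Fourier coefficients of order $\pm m$ are thus $O(L_j^{-5})$. Also $\theta^{1/4}\leq L_j^{-25}$. Hence $g^{(m)}$ represents $\omega_jv_m$ with error $C\omega_jL_j^{-1/2}$. The unit vector $\xi_j=v_m/\norm{v_m}\in H_j$ is therefore represented with error $CL_j^{-1/4}\leq CL^{-25}$.
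\end{proof}

\subsection{Almost invariant subspaces}
The errors in Proposition \ref{Reach} are too large for Lemma \ref{Trace}, which multiplies them by $\theta^{-2}$. We now make them negligible, using the corner of the norm $N$ along $G_j$.

\begin{lemma}\label{Corner}
For each $j=1,\ldots,8$, there is an almost fixed vector $x_j\in G_j$ with $\norm{x_j-\xi_j}\leq CL^{-5}$.
\end{lemma}

\begin{proof}
Let $g$ represent $\xi_j$ with error $CL^{-25}$, and take $x$ as in Lemma \ref{Dual}(iii). Then $\norm{x-\xi_j}\leq CL^{-5}$. Let $x_j$ be the point of $G_j$ nearest to $x$ for $\norm\cdot$. Since $\xi_j\in G_j$, we have $\norm{x_j-\xi_j}\leq CL^{-5}$.

Write $x=x_j+\alpha y$, with $\alpha=d_j(x)$ and $\norm y=1$. It suffices to show that $\alpha$ is negligible, and we may assume that $\alpha>0$. For $z\in G_j$ we have $\norm{y+z}\geq1$. Taking $\norm z=\sqrt\theta$ and using Lemma \ref{Mazur}, we deduce by homogeneity that
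\begin{equation}\label{Orth}
|\ip{My}{Mz}|\leq C\sqrt\theta\,\norm z,\qquad z\in G_j.
\end{equation}
In particular $|g(y)|\leq CL^{-25}$.

Let $u=Mx_j/\norm{x_j}$, so that $\norm{u-\xi_j}\leq CL^{-5}$. By (\ref{Psi}), $\nabla\psi(\xi_j)=0$, hence $\kappa\nabla\psi(u)=O(L^{-15})$. By the choice of $U_0$, both $\dist(\Phi_0(u),H')$ and $\norm{U_0^*u}$ are $O(L^{-5})$. Lemma \ref{Grad}(i) then shows that
$$
\nabla\nu(u)\in u+H'+O(L^{-15}).
$$
As $x_j\in G_j$ and $H'\subset G_j$, (\ref{Orth}) gives $|\ip{My}{\nabla\nu(u)}|\leq CL^{-15}$. By convexity and (\ref{Taylor}),
$$
\frac{N_0(x)-N_0(x_j)}\alpha\geq\frac{N_0(x_j)-N_0(x_j-\sqrt\theta\,y)}{\sqrt\theta}\geq-CL^{-15}.
$$

Next let $i\neq j$. By (\ref{Far}), $d_i(x_j)\geq1-CL^{-5}$. By (\ref{Orth}) and Lemma \ref{Mazur},
$$
d_i(x_j-L^{-2}y)\leq\norm{\xi_j-L^{-2}y}+CL^{-5}\leq1+CL^{-4}.
$$
Convexity now yields $d_i(x)-d_i(x_j)\geq-CL^{-2}\alpha$. Finally $d_j(x)-d_j(x_j)=\alpha$. Adding up, we obtain
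$$
N(x)-N(x_j)\geq(\rho-CL^{-14})\alpha\geq\rho\alpha/2.
$$
On the other hand, $N^*(g)\geq1/2$ and
$$
N^*(g)\bigl(N(x)-N(x_j)\bigr)\leq\bigl(N^*(g)-\re g(x)\bigr)+\alpha\re g(y).
$$
The first term on the right is negligible, and the second is at most $CL^{-25}\alpha$. Since $\rho=L^{-12}$, it follows that $\alpha$ is negligible.
\end{proof}

\begin{proposition}\label{Mean}
There is a contraction $E$ on $X$ such that $\norm{TE-E}$ is negligible and $\norm{Eu-u}=o(1)$ for all unit vectors $u\in H_0$.
\end{proposition}

\begin{proof}
By Proposition \ref{Reach}, there is an almost fixed vector $x_0$ at distance $o(1)$ from a unit vector $u_0\in H_0$. Let $\sigma>0$ be a negligible bound for the numbers $N(Tx_j-x_j)$, $0\leq j\leq8$. Put
$$
E=\frac1m\sum_{k<m}T^k,\qquad m=\lceil\sigma^{-1/2}\rceil.
$$
Then $TE-E$ has negligible norm, and $N(Ex_j-x_j)\leq\eta$ for $0\leq j\leq8$, where $\eta=2\sqrt\sigma$.

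Let $j\geq1$, let $z\in G_j$ with $\norm z\leq1$, and let $s>0$. Since $E$ is a contraction,
$$
N(x_j\pm sEz)\leq N(x_j\pm sz)+\eta.
$$
Add these two inequalities and write $N=N'+\rho d_j$. We use the convexity of $N'$ on the left. On the right we use Lemma \ref{Basic}(ii), which applies because $d_i(x_j)\geq1/2$ for $i\neq j$. As $d_j(x_j\pm sz)=0$, we get
$$
2N'(x_j)+2\rho s\,d_j(Ez)\leq2N'(x_j)+C\theta^{-1}s^2+2\eta.
$$
The choice $s=\sqrt\eta$ shows that $\gamma(E)$ is negligible.

By Lemma \ref{Trace}, $\norm{b_\emptyset Ea_\emptyset-\lambda I}\leq C\theta$ for some $\lambda\in\C$. Since $Eu_0=u_0+o(1)$, we have $\lambda=1+o(1)$. Thus for any unit vector $u\in H_0$, the $H_0$-component of $Eu$ is $u+o(1)$, while $\norm{Eu}\leq1+C\kappa$. In view of the formula for the norm of $Z$, the rest of $Eu$ has norm $o(1)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{Rigid}]
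Condition (E) was checked in Lemma \ref{Basic}, so it remains to show that $\norm{T-I}$ is negligible.

Let $u\in H_0$ be a unit vector. The vector $x=Eu$ is almost fixed and $Mx=u+o(1)$. By Lemma \ref{Dual}, $\norm x\nabla\nu(Mx)$ is represented with error $C\rho$. By Lemma \ref{Grad}(i), the terms $\omega_j\nabla h_j$ are $O(L^{-21/2})$. Since $\kappa=L^{-10}$, we deduce that
\begin{equation}\label{Rep}
M(Eu)+\kappa\nabla\psi(u)\quad\text{is represented with error }o(1)\kappa.
\end{equation}
In particular, every unit vector of $H_0$ is represented with error $o(1)$.

Now let $y\in\cH$ be an arbitrary unit vector. Put $v=Uy$ and $u_\pm=(e_0\pm v)/\sqrt2$. These are unit vectors of $H_0$. By Lemma \ref{Mazur},
$$
M(Eu_+)-M(Eu_-)-\sqrt2\,M(Ev)=O(\theta).
$$
Applying (\ref{Rep}) to $u_+$, $u_-$ and $v$, we find that
$$
\nabla\psi(u_+)-\nabla\psi(u_-)-\sqrt2\,\nabla\psi(v)
$$
is represented with error $o(1)$. We have $U^*e_0=0$ and $U^*v=y$. So by (\ref{Psi}) this vector equals $y/\sqrt2+\xi$, where $\xi\in H_0$ and $\norm\xi\leq C$. It follows that $y$ is represented with error $o(1)$, hence with error $1/2$.

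Finally let $x\in X$ be a unit vector such that $z=x-Tx\neq0$. Let $g$ represent $Mz/\norm z$ with error $1/2$. Then
$$
\norm z/2\leq|g(z)|=|(g-T^*g)(x)|.
$$
The right-hand side is negligible, uniformly in $x$. This proves (R).
\end{proof}

\begin{theorem}\label{Main}
For every $\varepsilon>0$, there exist $p\in(2,2+\varepsilon)$ and a separable uniformly convex Banach space $X$ with the following properties.
\begin{itemize}
\item[(i)] For every contraction $T\colon X\to X$ and every polynomial $f$,
$$
\norm{f(T)}\leq(1+\varepsilon)\sup\{|f(z)|\,:\,z\in\D\}.
$$
\item[(ii)] The space $X$ is $(1+\varepsilon)$-isomorphic to a subspace of $L^p$ and contains an isomorphic copy of $\ell^p$. In particular, it is not isomorphic to a Hilbert space.
\end{itemize}
\end{theorem}

\begin{proof}
Take the space $X$ of Section 3, with $L$ large enough. The constant $A$ in Theorem \ref{Rigid} does not depend on $L$, so (i) follows from Theorem \ref{Criterion}. Uniform convexity and the first part of (ii) follow from Lemma \ref{Basic}(i).

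Fix a nonzero $u\in H_0$ and words $w_k$ of length $3k$, $k\geq1$. The vectors $a_{w_k}u$ are disjointly supported in $\cL$. Hence they span an isometric copy of $\ell^p$ in $Z$.
\end{proof}

\begin{remark}
The space $X$ fails the approximation property. Otherwise, being reflexive, it would have the metric approximation property, by Grothendieck's theorem \cite[1.e.15]{LT}. There would then be finite rank contractions arbitrarily close to the identity on a three-dimensional subspace, contrary to (R). We do not know whether Theorem \ref{Main}(i) can hold, for every $\varepsilon>0$, on a non-Hilbertian space with a basis.
\end{remark}

\end{document}
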